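\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\ddbar}{i\partial\overline{\partial}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[K\"ahler-Einstein metrics at normal crossing cusps]{Asymptotics of K\"ahler-Einstein metrics\\at normal crossing cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D=\sum D_j$ be a simple normal crossing divisor in a projective manifold $X$ with $K_X+D$ ample, and let $\omega$ be the complete K\"ahler-Einstein metric on $X\setminus D$. Put $x_j=-1/\log|\zeta_j|^2$, where $\zeta_j$ cuts out $D_j$. If $D$ is smooth, then $\omega$ is known to be polyhomogeneous in these variables. In this paper, we determine what happens at the crossings. Along each component $D_1$ we compute the potential of $\omega$ up to $O(x_1)$, uniformly near strata of every codimension. The leading correction is explicit in terms of intersection numbers and changes its form across the walls $x_1=x_j^3$. Between the two walls at a double crossing, the interaction of the two cusps is governed by a Bessel function and has a continuum of decay rates. As a result, $\omega$ is not polyhomogeneous in general, but it is always good in the sense of Mumford.
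\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and main result}

By a \emph{pair} we mean a connected projective manifold $X$ of dimension $n$ with a simple normal crossing divisor $D=D_1+\cdots+D_m$ such that $K:=K_X+D$ is ample. The complement $X^\circ=X\setminus D$ carries a unique complete K\"ahler metric $\omega$ with ${\rm Ric}(\omega)=-\omega$ \cite{CY,Koba,TY}. It generalizes the hyperbolic metric of a punctured Riemann surface, and a basic problem is to describe it near $D$.

For smooth $D$ this problem has been solved. Schumacher \cite{Schu} showed that $\omega$ converges to the K\"ahler-Einstein metric of $D$ in the tangential directions. Wu \cite{Wu} developed weighted estimates and higher-order expansions, in a framework that allows crossings. Rochon-Zhang \cite{RZ} found that a term $x\log x$ with a topological coefficient must be included, and they proved that $\omega$ is polyhomogeneous if $D$ is smooth. Jiang-Shi \cite{JiangShi} gave another proof with refined estimates. If $D$ has crossings, then the K\"ahler-Ricci flow still preserves smoothness of the potential on a natural compactification with corners at all finite times \cite{RZ}. For its limit $\omega$, however, neither the leading correction at a crossing nor the question of polyhomogeneity has to our knowledge been settled. We settle both.

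A \emph{stratum} $Z$ is a connected component of an intersection of some of the $D_j$, where we include $X$ itself. The remaining components make $Z$ into a pair with log canonical bundle $K|_Z$, so $Z^\circ$ has a K\"ahler-Einstein metric $\omega_Z$. Choose defining sections $\zeta_j$ and smooth Hermitian metrics on $\mathcal{O}(D_j)$, and set
\begin{equation}
\sigma_j:=-{\log|\zeta_j|^2}\geq e^2,\quad x_j:=1/\sigma_j,\quad t_j:=\log\sigma_j.
\end{equation}
Fix $q\in D$ and number the components so that $D_1,\ldots,D_k$ are the ones through $q$. An \emph{adapted chart} is a small coordinate polydisc around $q$ in which $D_j=\{z_j=0\}$ for $j\leq k$. Put $w_j=\log z_j$ for $j\leq k$ and $w_j=z_j$ for $j>k$. Write $\omega=i\sum g_{j\bar l}\,dw_j\wedge d\bar w_l$ and $\phi:=\log\det(g_{j\bar l})$, so that $\omega=\ddbar\phi$. In the same way, every stratum $Z\ni q$ has a potential $\phi_Z$ (zero if $Z$ is a point), which we extend to the chart by the coordinate projection.

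For a stratum $Z\subset D_1$ of dimension $d$, define the slope
\begin{equation}
\mu(Z):=d\,\frac{D_1\cdot K^{d-1}\cdot Z}{K^d\cdot Z}\qquad(\mu(Z):=0\text{ if }d=0).
\end{equation}
For $J\subset I:=\{2,\ldots,k\}$, let $Z_J$ be the component of $D_1\cap\bigcap_{j\in J}D_j$ through $q$. With $\Phi$ the standard normal distribution function, let
\begin{gather}
p_b(s,t):=\Phi\Big(\frac{t-bs}{\sqrt s}\Big)-e^{2bt}\,\Phi\Big(\frac{-t-bs}{\sqrt s}\Big),\label{eq:p}\\
\Lambda:=\sum_{J\subset I}\mu(Z_J)\int_0^\infty p_{\frac32}(s,t_1)\prod_{j\in J}p_{\frac12}(s,t_j)\prod_{j\in I\setminus J}\big(1-p_{\frac12}(s,t_j)\big)\,ds.\label{eq:Lambda}
\end{gather}
Finally, let $\kappa:=\sqrt{5/2}$ and let $K_0$ be the modified Bessel function. For $\mathbf t=(t_1,t_2)$ put
\begin{equation}\label{eq:G}
G(\mathbf t):=\frac1\pi e^{\frac{t_1+t_2}{2}}K_0(\kappa|\mathbf t|),\qquad a(\mathbf t):=\kappa\frac{\mathbf t}{|\mathbf t|}-\Big(\frac12,\frac12\Big).
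\end{equation}
As $t_1/t_2$ runs through $(\frac13,3)$, the point $a(\mathbf t)$ runs through the arc
\[
\mathcal E:=\{a\in(0,1)^2: a_1(a_1+1)+a_2(a_2+1)=2\},
\]
and $G(\mathbf t)$ is comparable to $x_1^{a_1}x_2^{a_2}|\mathbf t|^{-1/2}$ for $a=a(\mathbf t)$.

\begin{mtheorem}
Let $(X,D)$ be a pair and let $q\in D$ be as above.

{\rm (1)} Define $\beta$ by $\phi=\phi_{D_1}+\log(2x_1^2)-2x_1\beta$. Then, uniformly on the complement of $D$ in a neighborhood of $q$,
\begin{equation}\label{eq:main1}
\beta=\Lambda+O(1),\qquad|\nabla_\omega^\ell\beta|_\omega=O_\ell(1)\;\,\text{for all}\;\,\ell\geq1.
\end{equation}

{\rm (2)} Let $k=2$ and $Z=Z_{\{2\}}$. There is a real-analytic function $A:\mathcal E\to\R$ such that, near $q$,
\begin{equation}\label{eq:main2}
\phi-\phi_{D_1}-\phi_{D_2}+\phi_Z=\big(A(a(\mathbf t))+o(1)\big)\,G(\mathbf t)
\end{equation}
as $|\mathbf t|\to\infty$ with $t_1/t_2$ in a compact subset of $(\frac13,3)$. Moreover,
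\begin{equation}\label{eq:main3}
\lim_{a\to(1,0)}(1-a_1)^2A(a)=\tfrac23\big(\mu(Z)-\mu(D_1)\big).
\end{equation}
Thus, if $\mu(Z)\neq\mu(D_1)$, then $G$ is the exact decay rate outside a discrete set of directions.
\end{mtheorem}

The $O(1)$ in \eqref{eq:main1} cannot be replaced by $o(1)$, because scaling the Hermitian metric on $\mathcal O(D_1)$ shifts $\beta$ by a constant to leading order. For $k=1$ we have $\Lambda=\frac23\mu(D_1)t_1$, which is the $x\log x$ term of \cite{RZ}. In general, $\Lambda$ is a smoothing of a piecewise linear function:
\begin{equation}\label{eq:PL}
\Lambda=\int_0^{2t_1/3}\mu\big(Z_{\{j\in I:\,2t_j>s\}}\big)\,ds+O(\sqrt{t_1}).
\end{equation}
For example, at a crossing of two curves on a surface,
\[
\phi=\phi_{D_1}+\log(2x_1^2)-\frac43\,\frac{D_1^2}{K\cdot D_1}\,x_1\max\Big\{\log\frac{x_2^3}{x_1},0\Big\}+O(x_1\sqrt{t_1}).
\]
So the logarithmic term switches off at the wall $x_1=x_2^3$. Part (2) describes what is left beyond this wall. On the diagonal $x_1=x_2=x$, the function $G$ has size $x^{\sqrt5-1}|{\log x}|^{-1/2}$.

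Put $\tilde x_j=-1/\log|z_j|^2$ for $j\leq k$. We call $\omega$ \emph{polyhomogeneous} if, in every adapted chart, the bounded function $\phi-\sum_{j\leq k}\log(2\tilde x_j^2)$ is polyhomogeneous in the sense of \cite{Mel} on the manifold with corners with coordinates $\tilde x_j\geq0$, $\arg z_j$ $(j\leq k)$ and $z_{k+1},\ldots,z_n$.

\begin{corollary}\label{cor:phg}
If $\mu(Z)\neq\mu(D_1)$ for some stratum $Z\subset D_1$, then $\omega$ is not polyhomogeneous.
\end{corollary}

This applies to every surface on which $D_1^2\neq0$ and $D_1$ meets another component. It also applies to every reducible simple normal crossing hypersurface of degree at least $n+2$ in $\mathbb P^n$, $n\geq2$, because there $\mu(Z)$ is a fixed positive multiple of $\dim Z$.

On the positive side, recall from \cite{Mum} that a Hermitian metric, defined over $X^\circ$ on a vector bundle over $X$, is \emph{good} if the following holds in local holomorphic frames. Its entries and the inverse of its determinant are bounded by a power of $\sum\sigma_j$, and the entries of its connection matrix and their exterior derivatives are bounded with respect to the Poincar\'e metric.

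\begin{corollary}\label{cor:good}
For every pair, $\omega$ defines a good metric on $T_X(-{\log D})$.
\end{corollary}

This is not a consequence of bounded geometry, since the lengths of the vectors in a logarithmic frame have unbounded ratios. The corollary applies, for instance, to the level covers of the moduli space of curves whose Deligne-Mumford compactification is smooth with simple normal crossing boundary. In that setting, Liu-Sun-Yau \cite{LSY} proved goodness of the Weil-Petersson metric and of the Ricci metrics derived from it.

\subsection*{Overview of the proof}

Our strategy comes from the work of Fu-Hein-Jiang \cite{FHJ} on complex hyperbolic cusps. They identify the slowest decaying mode, $x$, with a rescaling of the Hermitian metric, i.e., with a shift of $\sigma$. After absorbing this shift into an exact model, they invert the linearized operator by means of Bessel functions and obtain the sharp size of the remainder. Parts (1) and (2) correspond to these two steps, and we also use their barrier $x-x^{1+\epsilon}$.

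Two things are different at a crossing. First, the shift $\beta$ is no longer a constant. It is an integral of the heat flow on the noncompact manifold $D_1^\circ$, which we need to know up to a bounded error, uniformly in space and time. The associated diffusion leaves the cusp along $D_j$ at speed $\frac12$, while $t_1$ decreases at speed $\frac32$. This explains the walls $t_1=3t_j$. We prove the heat flow estimate by induction on the dimension, correcting the error in one cusp after another as in Schwarz's alternating method. This is the main new ingredient.

Second, no single exact model is accurate enough for part (2). We use the alternating sum of four exact solutions, for which the nonlinear terms are small in $x_1$ and $x_2$ simultaneously. Decay rates that depend on the direction are familiar from linear analysis on product spaces; see Mazzeo-Vasy \cite{MV}.

\subsection*{Organization of the paper}

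Section \ref{sec:prelim} fixes notation and collects standard tools. In Section \ref{sec:leading} we prove part (1) and the two corollaries. In Section \ref{sec:corner} we prove part (2).

\section{Preliminaries}\label{sec:prelim}

\subsection{The model metric}

Adapted charts are always taken to be relatively compact in larger ones. In such a chart, put $\tilde\sigma_j=-{\log|z_j|^2}$ and $\tilde t_j=\log\tilde\sigma_j$ for $j\leq k$, and $\tilde x_j=1$ for $j>k$. The Poincar\'e metric is $g_P=\sum_{j=1}^n\tilde x_j^2|dw_j|^2$. Around any point $y$, the functions $\tilde x_j(y)(w_j-w_j(y))$ are quasi-coordinates \cite{CY,Koba}: on a ball of fixed size in the universal cover, they make $g_P$ uniformly equivalent to the Euclidean metric, with bounded derivatives of all orders. All Schauder estimates are taken on these balls.

A \emph{weight} is a positive function $\rho$ that varies by a bounded factor on such balls. A tensor is $\bO(\rho)$ if its components in quasi-coordinates and all their derivatives are $O(\rho)$. For functions, one may equivalently differentiate by the vector fields $\tilde x_j^{-1}\partial_{w_j}$ and their conjugates. We use the same notation on products of $Z^\circ$ with intervals. Smooth forms on $X$ are $\bO(1)$, and smooth functions that vanish on $D_j$ are $\bO(x_j^\infty)$. Since $\sigma_j-\tilde\sigma_j$ is smooth for $j\leq k$,
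\begin{equation}\label{eq:tj}
t_j-\tilde t_j=\bO(x_j),\qquad dt_j=\bO(1).
\end{equation}

\subsection{Results of Kobayashi and Tian-Yau}

\begin{theorem}[\cite{Koba,TY}]\label{thm:KTY}
In every adapted chart, $\omega$ is uniformly equivalent to $g_P$, and $\phi+2\sum_{j\leq k}\tilde t_j=\bO(1)$.
\end{theorem}

In particular, $\omega$ has finite volume and the $t_j$ are integrable. Write $\Delta={\rm tr}_\omega\ddbar$, and write $\Delta_Z$ for the same operator on $Z^\circ$. Let $N_j=\{t_j\geq c\}\subset X^\circ$, where $c$ is a large constant.

\begin{lemma}\label{lem:basic}
{\rm (a)} Stokes' theorem holds on $X^\circ$ for $\bO(1)$ forms. If $\Theta$ is a smooth closed $(1,1)$-form in the class $2\pi c_1(E)$ for a line bundle $E$, then ${\rm tr}_\omega\Theta$ has mean value $n\,E\cdot K^{n-1}/K^n$.

{\rm (b)} There is a $\lambda>0$ such that $-\Delta\geq\lambda$ on $L^2$ functions of mean zero.

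{\rm (c)} Let $P=\sum a^{j\bar l}\partial_j\partial_{\bar l}$ be elliptic on $N_1$, with coefficients bounded with respect to $\omega$. If $h$ is bounded above, $(P-1)h\geq0$ and $h|_{\partial N_1}\leq0$, then $h\leq0$. Likewise, a subsolution of $\partial_s-P$ on $[0,s_0]\times N_1$ that is bounded above, and nonpositive on the parabolic boundary, is nonpositive.
\end{lemma}

\begin{proof}
The function $\tau=\sum t_j$ is proper and $d\tau=\bO(1)$. Cutoff functions of $\epsilon\tau$ give Stokes' theorem. By Theorem \ref{thm:KTY}, $\omega$ differs from a smooth form in $2\pi c_1(K)$ by the differential of an $\bO(1)$ form, and (a) follows. For (b), a disc and a hyperbolic cusp satisfy a Neumann Poincar\'e inequality. Hence so do their products, and so does the connected manifold $X^\circ$, which is covered by finitely many such products; cf.~\cite{Auv}. For (c), apply the usual maximum principle to $h-\epsilon(\tau+C)$ or $h-\epsilon(\tau+Cs)$ with $C>\sup|P\tau|$, and let $\epsilon\to0$.
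\end{proof}

\subsection{The model operator}\label{ss:modelop}

Let $Y=D_1$ and drop the index $1$ from $\sigma,x,t$. The K\"ahler-Einstein equation in an adapted chart is
\[
\mathcal M(\phi):=\log\det(\partial_{w_j}\partial_{\bar w_l}\phi)-\phi=0.
\]
It has the exact solution $\phi_\times:=\phi_Y+\log(2\tilde x^2)$, which describes the product of $Y^\circ$ with a hyperbolic cusp. On functions of $(\tilde t,y)$ with $y\in Y^\circ$, its Laplacian $\Delta_\times$ acts as $\Delta_Y+L$, where $L:=\frac12(\partial_t^2-\partial_t)$. We have
\begin{equation}\label{eq:L}
Lx^a=\tfrac12a(a+1)x^a,\qquad(L-1)(xv)=x\big(\tfrac12v_{tt}-\tfrac32v_t\big).
\end{equation}

Cover $Y$ by finitely many adapted charts, with coordinate projections $\pi_\alpha$ to $Y$ and a smooth partition of unity $\chi_\alpha$. A function $h(t,y)$ then lifts to the function $h^\sharp:=\sum\chi_\alpha h(t,\pi_\alpha)$ on $N_1$.

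\begin{lemma}\label{lem:lift}
Suppose that $dh=\bO(\rho)$. Then $h(t,\pi_\alpha)-h(t,\pi_{\alpha'})=\bO(x^\infty\rho)$ on overlaps. If $P$ is as in Lemma \ref{lem:basic} and $P-\Delta_\times$ has $\bO(\eta)$ coefficients for a weight $\eta\geq x$, then
\[
Ph^\sharp=\big((\Delta_Y+L)h\big)^\sharp+\bO(\eta\rho).
\]
\end{lemma}

\begin{proof}
Two local equations of a component of $D$ differ by a unit. Hence, for every logarithmic coordinate $w$ on $Y$, the function $w\circ\pi_\alpha-w\circ\pi_{\alpha'}$ has a branch that is holomorphic across $D$ and vanishes on $Y$. This branch is $\bO(x^\infty)$, so the first claim follows from Taylor's formula. Together with \eqref{eq:tj} it gives $h^\sharp=h(\tilde t,\pi_\alpha)+\bO(x\rho)$ in each chart. The same holds for $(\Delta_Y+L)h$, and the second claim follows.
\end{proof}

The function $p_b(s,t)$ of \eqref{eq:p} solves
\begin{equation}\label{eq:pheat}
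\partial_sp_b=\tfrac12\partial_t^2p_b-b\,\partial_tp_b,\qquad p_b(0,t)=1\;\,(t>0),\qquad p_b(s,0)=0.
\end{equation}
It is the probability that $T_b(t)>s$, where $T_b(t)$ is the time at which Brownian motion with drift $-b$, started at $t$, first hits $0$; see \cite[Section 3.5.C]{KS}. The process $t\mapsto T_b(t)$ has independent stationary increments, mean $t/b$ and variance $t/b^3$. In particular, $p_b$ decreases in $s$ and increases in $t$, and
\begin{equation}\label{eq:pL1}
\int_0^\infty|p_b(s,t)-p_b(s,t')|\,ds=\frac{|t-t'|}{b}\quad\text{for all}\;\,t,t'\geq0.
\end{equation}
Thus $\Lambda$ is a Lipschitz function of $(t_1,\ldots,t_k)$, and
\begin{equation}\label{eq:Lambdarough}
\Lambda=O(t_1),\qquad\Lambda=\tfrac23\mu(D_1)t_1+O\Big(\sum\nolimits_{j\in I}t_j\Big).
\end{equation}
By the variance formula, $p_b(\cdot,t)$ is within $O(\sqrt t)$ of the indicator function of $[0,t/b]$ in $L^1$. This proves \eqref{eq:PL}, where for $t_j>t_1$ we also use $p_{1/2}(s,t_j)\geq p_{1/2}(s,t_1)$.

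\section{The leading term along a component}\label{sec:leading}

In this section we prove part (1) of the Main Theorem. Section \ref{ss:rough} reduces it to a linear problem on $Y^\circ$, which is solved in Section \ref{ss:heat}.

\subsection{Preliminary estimates}\label{ss:rough}

Keep the notation of Section \ref{ss:modelop}. In the chart with index $\alpha$, put
\[
u_\alpha:=\phi-\phi_Y-\log(2x^2).
\]
A change of chart adds $\log|\mathcal J|^2$ to $\phi$, where the Jacobian $\mathcal J$ of the logarithmic coordinates is a holomorphic unit. Its restriction to $Y$ is the corresponding Jacobian for $Y$. As $d\phi_Y=\bO(1)$, Lemma \ref{lem:lift} gives
\begin{equation}\label{eq:ualpha}
u_\alpha-u_{\alpha'}=\bO(x^\infty).
\end{equation}
Define $u:=\sum\chi_\alpha u_\alpha$ on $N_1$. By Theorem \ref{thm:KTY}, $u=\bO(1)$. Let $\Theta\in2\pi c_1(\mathcal O(Y))$ be the smooth form extending $\ddbar\sigma$, and let $f:={\rm tr}_{\omega_Y}(\Theta|_Y)$.

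Locally $\sigma=\tilde\sigma+\psi$ with $\psi$ smooth and $\ddbar\psi=\Theta$. Hence
\[
\phi-u=\phi_\times-2\tilde x\,\psi|_Y+\bO(x^2).
\]
In particular, $\omega_0:=\omega-\ddbar u$ is a K\"ahler form uniformly equivalent to $\omega$ on $N_1$ if $c$ is large. Since $\mathcal M(\phi_\times)=0$ and $(L-1)x=0$, we obtain $\mathcal M(\phi-u)=-2xf^\sharp+\bO(x^2)$. Subtracting this from $\mathcal M(\phi)=0$ yields
\begin{equation}\label{eq:Pu}
(P-1)u=2xf^\sharp+\bO(x^2),\qquad P:=\int_0^1\Delta_{(1-r)\omega_0+r\omega}\,dr.
\end{equation}
The operator $P$ is globally defined on $N_1$ and uniformly elliptic, with $\bO(1)$ coefficients.

\begin{lemma}\label{lem:rough}
We have $u=\bO(xt)$. Consequently $\phi-\phi_\times=\bO(xt)$, and both $P-\Delta_\times$ and $\Delta-\Delta_\times$ have $\bO(xt)$ coefficients.
\end{lemma}

\begin{proof}
We first obtain some decay, as in \cite{Schu,Wu}. By \eqref{eq:tj}, $|Px^\epsilon|\leq C\epsilon x^\epsilon$ for $\epsilon\in(0,1)$, so $(P-1)x^\epsilon\leq-\frac12x^\epsilon$ if $\epsilon$ is small. Lemma \ref{lem:basic}(c) gives $|u|\leq Cx^\epsilon$, and Schauder estimates give $u=\bO(x^\epsilon)$. Therefore $P-\Delta_\times$ has $\bO(x^\epsilon)$ coefficients. By Lemma \ref{lem:lift} and \eqref{eq:L},
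\[
(P-1)(xt)=-\tfrac32x+O(x^{1+\epsilon}t)\leq-x
\]
after increasing $c$. Now repeat the argument with the barrier $xt$.
\end{proof}

\subsection{The heat flow on a pair}\label{ss:heat}

Here $(X,D)$ is an arbitrary pair. The result will later be applied to $Y$.

\begin{definition}
A function $f$ on $X$ is \emph{admissible} if the following holds for every stratum $Z$. The restriction $f|_{Z^\circ}$ is $\bO(1)$, and near every boundary component $Z'$ of $Z$ we have $f|_{Z^\circ}=(f|_{Z'^\circ})^\sharp+O(x_j^{1/2})$, where $D_j$ cuts out $Z'$ in $Z$. We write $\bar f(Z)$ for the mean of $f$ over $(Z^\circ,\omega_Z)$.
\end{definition}

Smooth functions are admissible. If $\Theta$ is a smooth real $(1,1)$-form, then the function that equals ${\rm tr}_{\omega_Z}(\Theta|_Z)$ on each $Z^\circ$ is admissible. This follows from Lemma \ref{lem:rough}, because the components of $\Theta$ that involve $dz_j$ or $d\bar z_j$ have norm $O(x_j^\infty)$.

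Write $p=p_{1/2}$. Let $q\in X$ and $I_q=\{j:q\in D_j\}$. For $J\subset I_q$, let $S_J$ be the component of $\bigcap_{j\in J}D_j$ through $q$, with $S_\emptyset=X$. Near $q$, define
\begin{equation}\label{eq:F}
F_f(s):=\sum_{J\subset I_q}\bar f(S_J)\prod_{j\in J}p(s,t_j)\prod_{j\in I_q\setminus J}(1-p(s,t_j)),\qquad W_f(s):=\int_0^sF_f(r)\,dr.
\end{equation}
By \eqref{eq:pL1}, $W_f$ is Lipschitz in $s$ and in the $t_j$, with uniform constants. So it changes only by $O(1)$ if a bounded $t_j$ is replaced by $0$, which amounts to deleting $j$ from $I_q$. By compactness, the expressions attached to different points $q$ therefore agree up to $O(1)$ on overlaps. Using a finite cover, we regard $W_f$ as a function on $[0,\infty)\times X^\circ$, well defined up to $O(1)$.

\begin{proposition}\label{prop:heat}
If $f$ is admissible, then $H_f(s):=\int_0^se^{r\Delta}f\,dr$ satisfies $H_f=W_f+O(1)$ on $[0,\infty)\times X^\circ$.
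\end{proposition}

Integration by parts turns this estimate into the following one. If $\vartheta:[0,\infty)\to[0,1]$ is monotone, then near $q$
\begin{equation}\label{eq:monotone}
\Big|\int_0^s\vartheta(r)\big(e^{r\Delta}f-F_f(r)\big)\,dr\Big|\leq C,
\end{equation}
with $C$ independent of $s$ and $\vartheta$.

\begin{proof}[Proof of Proposition \ref{prop:heat}]
We use induction on $\dim X$. There is nothing to prove for a point. Put $E:=H_f-W_f$.\medskip

\noindent\emph{Claim 1}: $E$ is bounded on $[0,\infty)\times\Omega$ for every compact $\Omega\subset X^\circ$.\medskip

\noindent\emph{Proof}: By \eqref{eq:pL1}, $W_f-\bar f(X)s$ is bounded there. By Lemma \ref{lem:basic}(b), $H_f-\bar f(X)s$ is bounded in $L^2(X^\circ)$, uniformly in $s$. It solves the heat equation with bounded source and zero initial value, so local parabolic estimates bound it on $\Omega$.\hfill$\Box_{\text{Claim 1}}$\medskip

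\noindent\emph{Claim 2}: For every $j$ there is a function $H_j$ on $[0,\infty)\times N_j$ with
\[
H_j(0)=0,\qquad H_j=W_f+O(1),\qquad(\partial_s-\Delta)H_j=f+O(x_j^{1/2}).
\]

\noindent\emph{Proof}: Let $Z=D_j$ and $f'=f|_Z$. Each stratum $S\subset Z$ is a component of $S^+\cap D_j$ for a unique stratum $S^+\not\subset D_j$. Choose a smooth function $f''$ on $Z$ whose mean over $S$ is $\bar f(S^+)$ for every such $S$. To construct it, go through the strata in order of increasing dimension and add a bump function near a point of $S^\circ$. This only affects the strata that contain $S$.

Sorting the terms of \eqref{eq:F} according to whether $j\in J$, we find near each point of $Z$ that
\begin{equation}\label{eq:split}
F_f=p(\cdot,t_j)F_{f'}+(1-p(\cdot,t_j))F_{f''}
\end{equation}
as functions of the variables $t_l$. The functions $t_l$ on $X$ and on $Z$ differ by bounded amounts, which affects the integrals of \eqref{eq:split} only by $O(1)$. For $t>0$ define on $Z^\circ$
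\[
h(s,t):=\int_0^s\Big[p(r,t)\,e^{r\Delta_Z}f'+(1-p(r,t))\,e^{r\Delta_Z}f''\Big]dr.
\]
By \eqref{eq:pheat}, the integrand solves the heat equation of $\Delta_Z+L$ with initial value $f'$. Hence $(\partial_s-\Delta_Z-L)h=f'$ and $h(0)=0$.

By the inductive hypothesis in the form \eqref{eq:monotone}, $h$ differs by $O(1)$ from the integral of \eqref{eq:split} over $[0,s]$ with $t_j=t$. That integral is Lipschitz, so $h$ has bounded oscillation on unit parabolic cylinders. Parabolic Schauder estimates now give $dh=\bO(1)$ for $t\geq2$, uniformly in $s\geq0$. By Lemmas \ref{lem:lift} and \ref{lem:rough} and the admissibility of $f$, we can take $H_j=h^\sharp$.\hfill$\Box_{\text{Claim 2}}$\medskip

It remains to combine these local solutions. Let $V_j:=\sum_{l>j}\sigma_l^{1/2}$ for $0\leq j\leq m$. Then $V_0$ is proper and $V_m=0$. By Lemmas \ref{lem:lift} and \ref{lem:rough}, for each fixed $a\in\R$,
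\[
\Delta x_l^a=\big(\tfrac12a(a+1)+O(x_lt_l)\big)x_l^a\quad\text{on}\;\,X^\circ.
\]
Taking $a=-\frac12$ gives $\Delta V_j\leq-\frac18V_j+C$. Also $|\nabla V_j|\leq CV_j$. By \eqref{eq:tj}, it follows that $\Delta(x_j^\epsilon V_j)\leq x_j^\epsilon(-\frac18V_j+C\epsilon V_j+C)$, with $C$ independent of $\epsilon\in(0,\frac12)$. We fix $\epsilon$ small and then $c$ large, so that for all $j\geq1$,
\begin{equation}\label{eq:barriers}
\Delta(x_j^\epsilon V_j)\leq Cx_j^\epsilon,\qquad\Delta x_j^\epsilon\geq\tfrac\epsilon4x_j^\epsilon\quad\text{on}\;\,N_j.
\end{equation}

\noindent\emph{Claim 3}: There is a constant $C_*$ with the following property. Let $1\leq j\leq m$ and $B_0,B,s_0\geq0$. If $|E|\leq B_0+B(1+V_{j-1})$ on $[0,s_0]\times X^\circ$, then
\[
|E|\leq B_0+C_*+C_*B(1+V_j)\quad\text{on}\;\,[0,s_0]\times X^\circ.
\]

\noindent\emph{Proof}: On $\{t_j\leq c\}$ we have $1+V_{j-1}\leq C_1(1+V_j)$, which proves the claim there. Let $C_2$ bound $|H_j-W_f|$, and consider on $N_j$ the function
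\[
\Psi:=B_0+C_2+C_1B\big(1+e^{\epsilon c}x_j^\epsilon V_j\big)+C_3(1+B)(1-x_j^\epsilon).
\]
It dominates $|H_f-H_j|$ on the parabolic boundary. By \eqref{eq:barriers} and Claim 2, we can choose $C_3$ independently of $B_0,B,s_0$ so that $-\Delta\Psi\geq|(\partial_s-\Delta)(H_f-H_j)|$. Since $H_f-H_j$ is bounded for $s\leq s_0$, Lemma \ref{lem:basic}(c) gives $|H_f-H_j|\leq\Psi$. Thus $|E|\leq\Psi+C_2$ on $N_j$, where $e^{\epsilon c}x_j^\epsilon\leq1$.\hfill$\Box_{\text{Claim 3}}$\medskip

Let $M$ be the supremum of $|E|$ over $[0,s_0]\times X^\circ$, which is finite, and let $\delta:=\frac12C_*^{-m}$. By Claim 1, $|E|\leq B_0$ on $\{V_0\leq1/\delta\}$, with $B_0$ independent of $s_0$. Hence $|E|\leq B_0+\delta M(1+V_0)$ everywhere. Applying Claim 3 for $j=1,\ldots,m$, we obtain $M\leq B_0+mC_*+\frac12M$. This bounds $M$ independently of $s_0$.
\end{proof}

\subsection{Proof of part (1)}

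We return to the setting of Section \ref{ss:rough}. The function $f={\rm tr}_{\omega_Y}(\Theta|_Y)$ extends to an admissible function on $Y$, and $\bar f(Z)=\mu(Z)$ by Lemma \ref{lem:basic}(a). On $(0,\infty)\times Y^\circ$ define
\[
\beta_0:=\int_0^\infty p_{\frac32}(s,t)\,e^{s\Delta_Y}f\,ds.
\]
The function $p_{3/2}$ and its derivatives decay exponentially in $s$, locally uniformly in $t$, so \eqref{eq:pheat} gives
\begin{equation}\label{eq:beta0}
\big(\Delta_Y+\tfrac12\partial_t^2-\tfrac32\partial_t\big)\beta_0=\int_0^\infty\partial_s\big(p_{\frac32}\,e^{s\Delta_Y}f\big)\,ds=-f.
\end{equation}
By \eqref{eq:monotone}, $\beta_0=\Lambda+O(1)$ near every point of $Y$. Since $\Lambda$ is Lipschitz, $\beta_0$ has bounded oscillation on unit balls. Schauder estimates for \eqref{eq:beta0} then give $d\beta_0=\bO(1)$ and $\beta_0=\bO(t)$ for $t\geq2$.

Let $h:=u+2x\beta_0^\sharp$, which is a bounded function on $N_1$. Using \eqref{eq:L}, \eqref{eq:Pu}, \eqref{eq:beta0} and Lemmas \ref{lem:lift} and \ref{lem:rough}, we get
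\[
(P-1)h=\bO(x^2t^2),\qquad(P-1)(x-x^{3/2})=-\tfrac78x^{3/2}+O(x^2t).
\]
For large $c$, Lemma \ref{lem:basic}(c) therefore shows that $|h|\leq C(x-x^{3/2})$, and then $h=\bO(x)$ by Schauder estimates. By \eqref{eq:ualpha}, we conclude that $\beta=-u_\alpha/2x=\beta_0^\sharp+\bO(1)$. This proves \eqref{eq:main1}.\qed

\subsection{Proofs of the corollaries}

By \eqref{eq:tj} and \eqref{eq:Lambdarough}, part (1) can be restated as
\begin{equation}\label{eq:local}
\phi=\phi_{D_1}+\log(2\tilde x_1^2)-2\tilde x_1\tilde\beta,\qquad\tilde\beta=\Lambda(\tilde t_1,\ldots,\tilde t_k)+O(1),\qquad d\tilde\beta=\bO(1).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:phg}]
Choose $Z\subset D_1$ of maximal dimension with $\mu(Z)\neq\mu(D_1)$, and let $q\in Z^\circ$. Then $k\geq2$ and $\mu(Z_J)=\mu(D_1)$ for all $J\neq I$. Thus
\[
\Lambda=\tfrac23\mu(D_1)t_1+\big(\mu(Z)-\mu(D_1)\big)\,\mathbb E\min\big\{T_{\frac32}(t_1),T_{\frac12}(t_2),\ldots,T_{\frac12}(t_k)\big\},
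\]
where the hitting times are independent. Consider the curve $\tilde x_1=\epsilon^3$, $\tilde x_2=\cdots=\tilde x_k=\epsilon$, with all other coordinates fixed, and put $r=-{\log\epsilon}$. Along it, all of the hitting times have mean $2r$ and variance proportional to $r$. By the central limit theorem, with uniform integrability supplied by the variances, the expected minimum is $2r-(c_0+o(1))\sqrt r$ for some $c_0>0$. So \eqref{eq:local} gives
\begin{equation}\label{eq:halflog}
\phi-\phi_{D_1}-\log(2\tilde x_1^2)=\epsilon^3\big({-4}\mu(Z)\,r+(c_1+o(1))\sqrt r\,\big),\qquad c_1\neq0.
\end{equation}
The left-hand side is the difference between $\phi-\sum\log(2\tilde x_j^2)$ and its boundary value at $\tilde x_1=0$. Polyhomogeneity passes to boundary values and to restrictions to monomial curves \cite{Mel}. If $\omega$ were polyhomogeneous, then \eqref{eq:halflog} would therefore have an expansion in terms $\epsilon^\gamma(\log\epsilon)^\ell$ with integers $\ell$. This is impossible because $c_1\neq0$.
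\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:good}]
We use the frame $\partial_{w_1},\ldots,\partial_{w_n}$. By Theorem \ref{thm:KTY}, the matrix $\hat g_{j\bar l}:=g_{j\bar l}/(\tilde x_j\tilde x_l)$ and its inverse are $\bO(1)$, which gives the growth conditions on the metric. It suffices to show that
\[
\Gamma^i_{rj}=\sum\nolimits_lg^{i\bar l}\,\partial_{w_r}g_{j\bar l}=\bO(\tilde x_r),
\]
because then the connection forms $\sum_r\Gamma^i_{rj}dw_r$ are $\bO(1)$. Each term of the sum is $\bO(\tilde x_r\tilde x_j/\tilde x_i)$, so we are done if $i>k$ or $i=j$. Otherwise we may assume that $i=1\neq j$. By \eqref{eq:local},
\[
\partial_{w_j}\phi=\partial_{w_j}\phi_{D_1}+\bO(\tilde x_1\tilde x_j).
\]
Applying $\partial_{\bar w_1}$ shows that $\hat g_{j\bar1}=\bO(\tilde x_1)$ for all $j\neq1$. By Cramer's rule, also $\hat g^{1\bar l}=\bO(\tilde x_1)$ for all $l\neq1$. Every term of the sum thus gains the missing factor $\tilde x_1$.
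\end{proof}

\section{The remainder at a double crossing}\label{sec:corner}

We now prove part (2). Although the statement concerns a point of $Z^\circ$, the proof is global along $Z$. Put $\eta_j:=x_jt_j$ and $\eta:=\min\{\eta_1,\eta_2\}$. Let $\mathcal L:=L_1+L_2-1$, where $L_j$ is the operator $L$ in the variable $t_j$. In any adapted chart centered on $Z$, define
\[
U:=\phi-\phi_{D_1}-\phi_{D_2}+\phi_Z.
\]

\subsection{A representation formula}

\begin{lemma}\label{lem:reduce}
For some $c_0$ there is a function $\hat U$ on $[c_0,\infty)^2\times Z^\circ$ such that
\begin{equation}\label{eq:Uhat}
\hat U=\bO(\eta),\qquad(\Delta_Z+\mathcal L)\hat U=\bO(\eta_1\eta_2),
\end{equation}
and $U=\hat U(t_1,t_2,z_3,\ldots,z_n)+O(\eta_1\eta_2)$ in every adapted chart centered on $Z$.
\end{lemma}

\begin{proof}
In a given chart, put
\begin{gather*}
\phi_*:=\phi_Z+\log(2\tilde x_1^2)+\log(2\tilde x_2^2),\\
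v_1:=\phi_{D_2}-\phi_Z-\log(2\tilde x_1^2),\qquad v_2:=\phi_{D_1}-\phi_Z-\log(2\tilde x_2^2).
\end{gather*}
Then $\phi_*$, $\phi_*+v_1$, $\phi_*+v_2$ and $\phi=\phi_*+v_1+v_2+U$ all solve $\mathcal M=0$. Lemma \ref{lem:rough}, applied to the pairs $D_2$ and $X$, shows that $v_1$ and $v_1+U$ are $\bO(\eta_1)$. The same holds with the indices exchanged, so $U=\bO(\eta)$.

Write $\mathcal M(\phi_*+v)=(\Delta_*-1)v+Q(v)$, where $Q$ is a smooth function of $\ddbar v$ that vanishes to second order at zero. For large $t_1,t_2$ we have
\[
Q(v_1+v_2)-Q(v_1)-Q(v_2)=\bO(\eta_1\eta_2),\qquad Q(v_1+v_2+U)-Q(v_1+v_2)=\bO((\eta_1+\eta_2)\eta).
\]
As $(\eta_1+\eta_2)\eta\leq2\eta_1\eta_2$, the alternating sum of the four equations gives $(\Delta_*-1)U=\bO(\eta_1\eta_2)$.

Let $\bar U$ be the average of $U$ under the rotations of $z_1$ and $z_2$. These rotations preserve $\Delta_*$ and the vector fields $\tilde x_j^{-1}\partial_{w_j}$, and their orbits have diameter $O(x_1+x_2)$. Hence $U-\bar U=\bO(\eta_1\eta_2)$, and $\bar U$ satisfies \eqref{eq:Uhat} as a function of $(\tilde t_1,\tilde t_2,z_3,\ldots,z_n)$.

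Next we compare two charts. Let $u_\alpha$ and $u'_\alpha$ be the functions of Section \ref{ss:rough} for $D_1\subset X$ and for $Z\subset D_2$, both formed with $x_1$. Let $\pi'_\alpha$ be the coordinate projection to $D_2$. Then
\[
U_\alpha=u_\alpha-u'_\alpha\circ\pi'_\alpha+\bO(x_1x_2^\infty).
\]
By \eqref{eq:ualpha}, and by Lemma \ref{lem:lift} for $D_2$ with $\rho=\eta_1$, we get $U_\alpha-U_{\alpha'}=\bO(x_1^\infty)+\bO(\eta_1x_2^\infty)$. This is $\bO(\eta_1\eta_2)$ where $x_1\leq x_2$, and by symmetry the same bound holds where $x_2\leq x_1$.

Finally, replacing $\tilde t_j$ by $t_j$, or changing the projection to $Z$, moves the arguments of $\bar U_\alpha$ by $\bO(x_1+x_2)$. This changes its value by $\bO(\eta_1\eta_2)$. So the $\bar U_\alpha$ agree up to $\bO(\eta_1\eta_2)$ as functions on open subsets of $[c_0,\infty)^2\times Z^\circ$. We obtain $\hat U$ by patching them with a smooth partition of unity on $Z$.
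\end{proof}

Let $U_0(\mathbf t)$ be the mean of $\hat U(\mathbf t,\cdot)$ over $Z^\circ$. By Lemma \ref{lem:basic}(a), $U_0=\bO(\eta)$ and $\mathcal LU_0=\bO(\eta_1\eta_2)$. Fix a smooth function $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $c\geq c_0$, put $\chi_j=\chi(t_j-c)$ and
\begin{equation}\label{eq:R}
R:=\mathcal L(\chi_1\chi_2U_0)=\chi_1\chi_2\,\mathcal LU_0+\chi_1[L_2,\chi_2]U_0+\chi_2[L_1,\chi_1]U_0.
\end{equation}
Then $R$ is supported in $[c,\infty)^2$ and $R=O_c(\eta_1\eta_2)$. Observe that
\[
2\mathcal L=e^{\frac{t_1+t_2}2}\big(\partial_{t_1}^2+\partial_{t_2}^2-\kappa^2\big)e^{-\frac{t_1+t_2}2}.
\]
Hence the function $G$ of \eqref{eq:G} satisfies $\mathcal LG=-\delta_0$, and $G\in L^1(\R^2)$ because $\kappa>1/\sqrt2$. By the maximum principle, $\mathcal L$ is injective on bounded functions on $\R^2$. This proves the representation formula
\begin{equation}\label{eq:rep}
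U_0(\mathbf t)=-\int_{\R^2}G(\mathbf t-\mathbf t')R(\mathbf t')\,d\mathbf t'\quad\text{for}\;\,t_1,t_2\geq c+1.
\end{equation}

\subsection{Proof of part (2)}

Define
\begin{equation}\label{eq:A}
A(a):=-\int_{\R^2}e^{a\cdot\mathbf t}R(\mathbf t)\,d\mathbf t.
\end{equation}
This converges and is real-analytic on $\{a_1<1,\,a_2<1\}$. In Claims 1 and 2 below, $|\mathbf t|\to\infty$ while $a=a(\mathbf t)$ stays in a compact subset of $\mathcal E$. Then $\eta_1\eta_2=o(G)$, so these two claims and Lemma \ref{lem:reduce} together prove \eqref{eq:main2}.\medskip

\noindent\emph{Claim 1}: $U_0(\mathbf t)=(A(a)+o(1))G(\mathbf t)$. In particular, $A|_{\mathcal E}$ does not depend on $c$.\medskip

\noindent\emph{Proof}: We have $K_0(r)\leq\sqrt{\pi/2r}\,e^{-r}$ for all $r>0$, and the ratio of the two sides tends to $1$ as $r\to\infty$. Thus $G(\mathbf t-\mathbf t')/G(\mathbf t)-e^{a\cdot\mathbf t'}\to0$ locally uniformly in $\mathbf t'$. Since $|\mathbf t-\mathbf t'|\geq|\mathbf t|-\mathbf t\cdot\mathbf t'/|\mathbf t|$, we also have
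\[
\frac{G(\mathbf t-\mathbf t')}{G(\mathbf t)}\leq Ce^{a\cdot\mathbf t'}\frac{|\mathbf t|^{1/2}}{|\mathbf t-\mathbf t'|^{1/2}}.
\]
Moreover, $e^{a\cdot\mathbf t'}|R(\mathbf t')|\leq Ce^{-\epsilon|\mathbf t'|}$ for a uniform $\epsilon>0$. Divide \eqref{eq:rep} by $G(\mathbf t)$. The region $|\mathbf t'|\geq|\mathbf t|/2$ contributes an exponentially small amount, and dominated convergence applies on its complement.\hfill$\Box_{\text{Claim 1}}$\medskip

\noindent\emph{Claim 2}: $\hat U-U_0=o(G)$, uniformly on compact subsets of $Z^\circ$.\medskip

\noindent\emph{Proof}: We may assume that $\dim Z>0$. Let $\mathcal N(\mathbf t):=\|\hat U-U_0\|_{L^2(Z^\circ)}$ and let $\lambda$ be as in Lemma \ref{lem:basic}(b) for $Z$. Wherever $\mathcal N>0$, pairing \eqref{eq:Uhat} with $\hat U-U_0$ and using Cauchy-Schwarz gives
\[
(\mathcal L-\lambda)\mathcal N\geq-C\eta_1\eta_2.
\]
Put $a'=a+(\epsilon,\epsilon)$, where the uniform constant $\epsilon>0$ is so small that $a_j'\leq1-\epsilon$ and $\frac12\sum a'_j(a'_j+1)\leq1+\frac\lambda2$. For fixed $a'$, the function $\Psi=x_1^{a_1'}x_2^{a_2'}$ satisfies $(\mathcal L-\lambda)\Psi\leq-\frac\lambda2\Psi$ and $\eta_1\eta_2\leq C\Psi$ on the whole quadrant $[c_0,\infty)^2$. Since $\mathcal N\leq C\eta$, we have $\mathcal N\leq C\Psi$ on the boundary of the quadrant and $\mathcal N\to0$ at infinity. The maximum principle yields $\mathcal N\leq C\Psi$, with $C$ uniform in $a'$. Local elliptic estimates turn this into $|\hat U-U_0|\leq C\Psi$ over compact subsets of $Z^\circ$. At the given point $\mathbf t$ we have $\Psi\leq C(x_1x_2)^\epsilon|\mathbf t|^{1/2}G=o(G)$.\hfill$\Box_{\text{Claim 2}}$\medskip

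It remains to prove \eqref{eq:main3}. Apply part (1) to $D_1\subset X$ and to $Z\subset D_2$ at all points of $Z$. The normal bundle of $Z$ in $D_2$ is $\mathcal O(D_1)|_Z$, so the slope of $Z$ is $\mu(Z)$ in both cases. By \eqref{eq:Lambdarough},
\[
U=x_1\Big(\gamma t_1+O\Big(\sum\nolimits_{j\neq1}t_j\Big)\Big),\qquad\gamma:=\tfrac43\big(\mu(Z)-\mu(D_1)\big).
\]
The $t_j$ with $j\geq3$ are integrable over $Z^\circ$. Hence, on the strip $c\leq t_2\leq c+1$, Lemma \ref{lem:reduce} gives
\begin{equation}\label{eq:strip}
U_0=\big(\gamma+O(ce^{-c})\big)\,t_1e^{-t_1}+O_c(e^{-t_1}).
\end{equation}
Here and below, $O$ without a subscript is uniform in $c$.

Insert \eqref{eq:R} into \eqref{eq:A}, multiply by $(1-a_1)^2$, and let $a\to(1,0)$ with $c$ fixed. Note that $(1-a_1)^2\int\chi_1t_1e^{-(1-a_1)t_1}dt_1\to1$. In the limit, the first term of \eqref{eq:R} contributes $O(ce^{-c})$. The third term is supported where $t_1\leq c+1$ and contributes nothing. For the second term, integration by parts gives
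\[
-\int e^{a_2t_2}[L_2,\chi_2]U_0\,dt_2=\int e^{a_2t_2}\Big(\tfrac12\chi_2''+\big(\tfrac12+a_2\big)\chi_2'\Big)U_0\,dt_2.
\]
By \eqref{eq:strip}, its contribution is $\frac12\gamma+O(ce^{-c})$. Altogether,
\[
\limsup_{\mathcal E\ni a\to(1,0)}\big|(1-a_1)^2A(a)-\tfrac12\gamma\big|\leq Cce^{-c}.
\]
The left-hand side does not depend on $c$, so it vanishes. This proves \eqref{eq:main3} and the Main Theorem.\qed\medskip

We end with two questions that our results leave open. The first is to find an expansion to all orders. By \eqref{eq:main2} and \eqref{eq:halflog}, such an expansion has to involve exponents that depend on the ratios $t_i/t_j$, as well as transition layers of width $\sqrt{t_i}$ around the walls. The second is to locate the zeros of $A$. We have only shown that they are isolated when $\mu(Z)\neq\mu(D_1)$, and we do not know whether $A$ can then vanish in the diagonal direction.

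\end{document}
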